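# The exact ill-posedness criterion for the free boundary incompressible MHD and Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly at which smooth data the free boundary problem for incompressible ideal MHD exhibits norm inflation with infinite loss of derivatives. In dimension $d\ge3$ this happens if and only if the Taylor sign condition fails at some boundary point. In dimension two it happens if and only if the condition fails at a boundary zero of the magnetic field. When the failure is strict, generic $H^s$ velocities, $s>d/2+1$, have no $H^s$ solution. With zero magnetic field, this proves that the Taylor sign condition is necessary for the free boundary Euler equations.

## 1. Introduction

Let $\Omega_t$ be a bounded domain in $\mathbb R^d$, $d\ge2$, or in $\mathbb R^2\times\mathbb T$ (then $d=3$), with boundary $\Gamma_t$ and outer normal $n$. We study
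$$
\begin{gathered}
\partial_tv+v\cdot\nabla v+\nabla p=B\cdot\nabla B,\quad \partial_tB+v\cdot\nabla B=B\cdot\nabla v,\quad \operatorname{div}v=\operatorname{div}B=0\quad\text{in }\Omega_t,\\
p=0,\quad B\cdot n=0\quad\text{on }\Gamma_t,\qquad \Gamma_t\text{ moves with }v .
\end{gathered}\tag{1}
$$
The permeability has been absorbed in $B$. The case $B=0$ is the free boundary Euler system.

A *datum* $(\Omega,v_0,B_0)$ consists of a smooth bounded domain and divergence-free fields in $C^\infty(\overline\Omega)$, with $B_0$ tangent to $\Gamma=\partial\Omega$. Data *converge in $C^\infty$* if the fields do so after pullback by diffeomorphisms of the domains that tend to the identity in $C^\infty$. With $\Delta^{-1}$ the Dirichlet inverse on $\Omega$, the initial pressure and the Taylor coefficient are
$$p_0=\Delta^{-1}\big(\operatorname{tr}(\nabla B_0)^2-\operatorname{tr}(\nabla v_0)^2\big),\qquad a=-\partial_np_0 .$$
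The *Taylor sign condition* is $a>0$ on $\Gamma$.

Put $X=B_0\cdot\nabla$, $D_\pm=\partial_t\pm X$ and $\Box=D_+D_-$. If $\eta$ is the flow of $v$, then $B\circ\eta=X\eta$. With $q=p\circ\eta$ and $\nabla_\eta=(\nabla\eta)^{-T}\nabla$, system (1) becomes
$$\Box\eta+\nabla_\eta q=0,\quad \det\nabla\eta=1,\quad q|_\Gamma=0,\qquad \eta(0)=x,\quad\partial_t\eta(0)=v_0. \tag{2}$$

### Previous results

Under the Taylor sign condition, a priori estimates are due to Hao and Luo [8] and existence to Gu and Wang [5]. Ifrim, Pineau, Tataru and Taylor [10, 11] proved Hadamard well-posedness in $\mathbb R^d$ for $s>d/2+1$. For $d=2$, Liu and Luo [13] proved well-posedness without the sign condition when $B_0$ has no zero on $\Gamma$.

Nonlinear ill-posedness has been obtained only at rigid rotations.

- Ebin [2] proved discontinuous dependence for the Euler equations at the rotating disc.
- Hao and Luo [9] stated the same for the disc with $v_0=x^\perp$, $B_0=bx^\perp$, $|b|\ll1$, with divergence in $H^s$, $s\ge2$. Both papers assume that the perturbed solutions exist on a common time interval.
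- Hao [6] lifted Ebin's example to the periodic cylinder. In [7] he proved *linear* ill-posedness of the magnetized rotating cylinder for $0<b^2<1$.

For general plasma–vacuum states, Trakhinin [17] found the ill-posedness criterion for the linearized problem with frozen coefficients. The general necessity of the Taylor sign condition is recorded as unproved, even for the Euler equations, in [10, §1] and again in [6, 7].

### New results

Call $x_0\in\Gamma$ **unstable** if $a(x_0)\le0$ and some nonzero vector tangent to $\Gamma$ at $x_0$ is orthogonal to $B_0(x_0)$. Call it **strictly unstable** if also $a(x_0)<0$. The orthogonality condition is automatic for $d\ge3$, and means $B_0(x_0)=0$ for $d=2$.

Set $s_*=1$ if $d\ge3$ or $B_0\equiv0$, and $s_*=5/4$ otherwise. Sobolev norms on domains are restriction norms.

**Theorem A (norm inflation).** *Suppose a datum has an unstable point. Then there are analytic data converging to it in $C^\infty$, times $T_j\to0$, and smooth solutions of (1) on $[0,T_j]$ with these data, whose velocities and boundary normals satisfy*
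$$\|v_j(T_j)\|_{H^{s_*+\varepsilon}}\to\infty,\qquad \|v_j(T_j)\|_{C^{1/2+\varepsilon}}\to\infty,\qquad \|n_j(T_j)\|_{C^\varepsilon}\to\infty$$
*for every $\varepsilon\in(0,\frac12)$. The first two limits also hold for $\partial_t\eta_j(T_j)$. If $B_0\equiv0$, the solutions have $B\equiv0$. If the datum is analytic and has a strictly unstable point, only the velocity needs to be perturbed.*

The spaces $C^{1/2}$ for $v$ and $C^0$ for $n$ are critical for the scaling of (1) described in [11].

By an *$H^s$ solution* we mean a solution of (2) with $D_\pm\eta\in L^\infty_tH^s(\Omega)$ and $q\in L^\infty_tH^1_0(\Omega)$.

**Theorem B (generic nonexistence).** *Fix smooth $\Omega$ and $B_0$ as above, and $s>d/2+1$. In the space of divergence-free fields in $H^s(\Omega)$, let $\mathcal U$ be the open set of $v_0$ that have a strictly unstable point. For all $v_0\in\mathcal U$ outside a meagre set, there is no $H^s$ solution on any time interval.*

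**Theorem C (converse).** *Suppose a sequence of data converges in $C^\infty$ to a datum with no unstable point, and let $k>d/2+2$ be an integer. There are $T_0,C>0$ such that, for large $j$, every smooth solution with the $j$-th datum satisfies*
$$\|\eta-x\|_{H^k}+\|\partial_t\eta\|_{H^k}+\|X\eta\|_{H^k}\le C$$
*at all times $t\le T_0$ at which it is defined.*

Thus the conclusion of Theorem A holds **if and only if** there is an unstable point. Combined with [10, 11], this shows that the Taylor sign condition is necessary and sufficient for local well-posedness near a smooth datum, for MHD in $\mathbb R^d$ with $d\ge3$ and for Euler with $d\ge2$.

Theorem C is an a priori estimate, not an existence theorem. Its new case is the planar one in which each boundary point has either $a>0$ or $B_0\ne0$. Mixed conditions of this kind were proposed in [17], and treated under axial symmetry in [4].

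**The rotating states.** For $v_0=x^\perp$ and $B_0=bx^\perp$ one has $a=b^2-1$. On the periodic cylinder, nonlinear inflation therefore occurs exactly when $b^2\le1$. On the disc it occurs exactly when $b=0$.

The last statement corrects [9]. The difference between [9] and [13] has been attributed to the use of Lagrangian rather than Eulerian variables. But Theorem C bounds the flow map itself, so the conclusion of [9] cannot hold for smooth solutions when $b\neq0$. In Section 5 of the arXiv version of [9], the tension term is left undifferentiated in the linearization. This loses the stabilizing term $X^2\bar z^k=-b^2k^2\bar z^k$.

**Method.** As in Métivier [14] and Morisse [15], we use majorant series to construct analytic solutions over many e-folding times. Starting from $C^\infty$-small perturbations requires an almost exact bound for the growth rate. We obtain it by adapting the radius of analyticity to $|a(x)|$ and estimating a high power of the linearized pressure operator. Theorem B uses duality with wave packets, in the spirit of Jeong and Oh [12].

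Besides standard Sobolev space facts, we use Schauder estimates [3], and analyticity up to the boundary for the Dirichlet and Neumann problems with analytic domain and data [16].

### Conventions

Let $\mathcal P=\nabla\Delta^{-1}\operatorname{div}$, and let $\mathcal H=1-\Delta^{-1}\Delta$ be harmonic extension of the trace. The main operator is
$$\mathcal Aw=\nabla\mathcal H(\nabla p_0\cdot w)=(1-\mathcal P)\nabla(\nabla p_0\cdot w).$$
Let $r$ be a positive multiple of $\Delta^{-1}1$. Then $r<0$ in $\Omega$, and $\partial_nr>0$ by Hopf's lemma. Extend $n$ and $a$ to $\overline\Omega$ by
$$N=\nabla r/(|\nabla r|^2+r^2)^{1/2},\qquad a=-N\cdot\nabla p_0 .$$
For an analytic datum, $r,N,p_0,a$ are analytic on $\overline\Omega$.

Until Section 6.3, $x_0$ is strictly unstable. If $d\ge3$, we move $x_0$ slightly so that either $B_0(x_0)\ne0$ or $B_0$ vanishes on $\Gamma$ near $x_0$. Rescaling time and $r$, we arrange
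$$a(x_0)=-1,\qquad \nabla r(x_0)=\nabla p_0(x_0)=n_0:=n(x_0).$$
Fix an integer $\kappa\ge1$ and $0<\beta\le1/(10d)$, and set $\alpha=\beta/10$, $\delta=\beta/(20\kappa)$. Constants may depend on these choices, but not on the frequency $\lambda\to\infty$. Whenever analytic norms are used, the datum is assumed analytic.

## 2. Analytic norms

By uniform approximation, choose an analytic function $m$ with
$$m>|a|\ \text{ on }\overline\Omega,\qquad m(x_0)<1+\delta .$$
A *letter* is one of the vector fields
$$Z_\omega=m\,(\omega-(\omega\cdot N)N)\cdot\nabla\quad(|\omega|=1),\qquad \epsilon_0\partial_1,\dots,\epsilon_0\partial_d,$$
where $\epsilon_0\in(0,1]$ is fixed in Lemma 1. The $Z_\omega$ are tangent to $\Gamma$ and span its tangent spaces. A *word* $Z_I$ is a product of $|I|$ letters. For $u\in C^\infty(\overline\Omega)$ define the formal series
$$\langle u\rangle=\sum_{k\ge0}\frac{\rho^k}{k!}\sup_{|I|=k}\|Z_Iu\|_{C^\alpha},$$
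and write $\langle u\rangle_\rho$ for its value at $\rho$. For vectors and matrices we sum over entries.

We write $\partial=d/d\rho$, and $\ll$ for coefficientwise inequality. The symbol $\mathsf C$ denotes a series with nonnegative coefficients and positive radius of convergence, independent of the functions being estimated. Note that $\partial$ preserves $\ll$. By Leibniz' rule and the definition,
$$\langle uv\rangle\ll\langle u\rangle\langle v\rangle,\qquad \langle Zu\rangle\ll\partial\langle u\rangle\quad\text{for each letter }Z. \tag{3}$$

Applying Cauchy's inequality $k$ times on nested complex balls gives, for holomorphic $g$ and small $R$,
$$|Z_Ig(x)|\le k!\,(C/R)^k\sup_{|z-x|\le R}|g(z)|,\qquad |I|=k. \tag{4}$$
So $\langle g\rangle$ converges near $0$ exactly when $g$ is analytic on $\overline\Omega$. An analytic differential operator $L$ of order $j$ satisfies $\langle Lu\rangle\ll\mathsf C(1+\partial)^j\langle u\rangle$. Moreover,
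$$[Z_I,L]=\sum_{\emptyset\ne J\subset I}L_JZ_{I\setminus J}, \tag{5}$$
where the iterated commutator $L_J$ has order at most $j$ and coefficients bounded in $C^3$ by $C^{|J|}|J|!$. This bound follows like (4), since $L\mapsto[Z,L]$ acts on the coefficients of $L$ as a first order analytic system.

**Lemma 1.** *If $\epsilon_0$ is small, then for all smooth $F,f$ the function $u=\Delta^{-1}(\operatorname{div}F+f)$ satisfies*
$$(1+\partial)\langle u\rangle\ll\mathsf C(\langle F\rangle+\langle f\rangle).$$

*Proof.* Let $U_k=\sup_{|I|=k}\|Z_Iu\|_{C^{1,\alpha}}$ and $U=\sum U_k\rho^k/k!$. Then $(1+\partial)\langle u\rangle\ll CU$, and $\|Z_Iu\|_{C^{2,\alpha}}\le C(U_{|I|}+U_{|I|+1})$. Write $e_k$ for any nonnegative sequence with
$$\sum e_k\rho^k/k!\ll\rho\,\mathsf CU+\mathsf C(\langle F\rangle+\langle f\rangle).$$
Examples are $U_{k-1}$ and the sums $\sum_{i\ge1}\binom ki C^ii!\,U_{k-i}$ produced by (5). Let $|I|=k$.

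Suppose first that all letters of $Z_I$ have the form $Z_\omega$. Then $Z_Iu=0$ on $\Gamma$, and
$$\Delta Z_Iu=Z_I(\operatorname{div}F+f)-[Z_I,\Delta]u .$$
By (5), the right side is $\operatorname{div}F'+f'$ with $\|F'\|_{C^\alpha}+\|f'\|_{C^\alpha}\le e_k$. The divergence-form Schauder estimate gives $\|Z_Iu\|_{C^{1,\alpha}}\le e_k$.

Otherwise $Z_I=Z_J\epsilon_0\partial_iZ_{J'}$. Put $y=Z_JZ_{J'}u$. By (5),
$$\|Z_Iu-\epsilon_0\partial_iy\|_{C^{1,\alpha}}+\|\Delta y\|_{C^\alpha}\le e_k .$$
Since the $Z_\omega$ span $T\Gamma$, the Schauder estimate for the Dirichlet problem gives
$$\|y\|_{C^{2,\alpha}}\le C_0\big(\|\Delta y\|_{C^\alpha}+\|y\|_{C^{1,\alpha}}+\sup_\omega\|Z_\omega y\|_{C^{1,\alpha}}\big)\le C_0U_k+e_k,$$
with $C_0$ independent of $\epsilon_0$. Choose $\epsilon_0C_0\le\frac12$.

In both cases $\|Z_Iu\|_{C^{1,\alpha}}\le\frac12U_k+e_k$. Hence $U\ll\rho\mathsf CU+\mathsf C(\langle F\rangle+\langle f\rangle)$. Iterating proves the lemma, because $(1-\rho\mathsf C)^{-1}$ converges near $0$. ∎

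In particular, $\mathcal P$ is bounded in $\langle\cdot\rangle_\rho$, uniformly for small $\rho$, and
$$(1+\partial)\langle\mathcal Hg\rangle\ll\mathsf C(1+\partial)\langle g\rangle. \tag{6}$$
Let $\phi$ be harmonic and $L$ analytic of order $j$. Then $(1-\mathcal H)L\phi=\Delta^{-1}[\Delta,L]\phi$, and $[\Delta,L]$ has order $j+1$. Therefore
$$(1+\partial)\langle(1-\mathcal H)L\phi\rangle\ll\mathsf C(1+\partial)^j\langle\phi\rangle. \tag{7}$$

**Lemma 2.** *(i) $\langle\mathcal Aw\rangle+\langle[X,\mathcal A]w\rangle\ll\mathsf C(1+\partial)\langle w\rangle$.*

*(ii) There are an integer $k\ge1$ and a convergent series $\mathsf E$ with $\mathsf E(0)\le\frac1{4(2k+1)}$ such that*
$$\langle\mathcal A^kw\rangle\ll\mathsf E\,\partial^k\langle w\rangle+\mathsf C(1+\partial)^{k-1}\langle w\rangle .$$

*Proof.* Put $\phi=\mathcal H(\nabla p_0\cdot w)$. Since $X$ is tangent to $\Gamma$,
$$[X,\mathcal A]w=[X,\nabla]\phi+\nabla(1-\mathcal H)X\phi+\nabla\mathcal H\big((X\nabla p_0)\cdot w\big).$$
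So (i) follows from (6) and (7).

For (ii), let $Y=\nabla p_0\cdot\nabla$ and $k=2l+1$ with $l\ge1$. Then $\mathcal A^kw=\nabla(\mathcal HY)^{2l}\phi$. The differences $g_j=(\mathcal HY)^j\phi-\mathcal HY^j\phi$ satisfy
$$g_1=0,\qquad g_{j+1}=\mathcal HY\big(g_j-(1-\mathcal H)Y^j\phi\big).$$
By (6), (7) and induction, $(1+\partial)\langle g_j\rangle\ll\mathsf C_j(1+\partial)^j\langle\phi\rangle$. So it suffices to estimate $\nabla\mathcal HY^{2l}\phi$.

Define $c_l$ by $c_l\int(\omega\cdot\xi)^{2l}d\omega=|\xi|^{2l}$, where $d\omega$ is normalized measure on the unit sphere. Then $c_l^{1/l}\to1$, because $\|\omega_1\|_{L^{2l}}\to1$. At points of $\Gamma$, the principal symbol (with $\nabla$ replaced by $\xi$) of
$$Y^{2l}-(-1)^lc_l(a/m)^{2l}\int Z_\omega^{2l}\,d\omega$$
is $a^{2l}\big[(N\cdot\xi)^{2l}-((N\cdot\xi)^2-|\xi|^2)^l\big]$. This polynomial is divisible by $|\xi|^2$. Since $\Delta\phi=0$ and $\mathcal H$ depends only on the trace,
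$$\mathcal HY^{2l}\phi=(-1)^lc_l\,\mathcal H\Big((a/m)^{2l}\int Z_\omega^{2l}\phi\,d\omega\Big)+\mathcal HL\phi,$$
with $L$ analytic of order $2l-1$.

Now (3) and (6) give the stated inequality with $\mathsf E=\mathsf C\,c_l\langle(a/m)^{2l}\rangle$. This factor $\mathsf C$ comes from two uses of (6) and does not depend on $l$. As $\max|a/m|<1$, the number $\mathsf E(0)=\mathsf C(0)c_l\|(a/m)^{2l}\|_{C^\alpha}$ tends to zero exponentially. Take $l$ large. ∎

## 3. The linear estimate

Set
$$T=\kappa\lambda^{-1/2}\log\lambda,\qquad \rho(t)=\lambda^{-1}+\tfrac12\lambda^{-1/2}(T-t),\qquad \Theta=\tfrac12(\lambda^{1/2}+\lambda^{-1/2}\partial).$$
On $[0,T]$ we have $\rho(t)=O(\lambda^{-1}\log\lambda)$. Let $\|u\|_j$ and $\|u\|_j^\infty$ be the $L^1(0,T)$ and $L^\infty(0,T)$ norms of
$$t\longmapsto e^{\sqrt\lambda(T-t)/2}\,\big(\Theta^j\langle u(t)\rangle\big)(\rho(t)).$$
Let $\mathcal Y_j$ be the Banach space with norm $\|\cdot\|_j$. It embeds in $L^1_tC^k(\overline\Omega)$ for every $k$. Let $D_\pm^{-1}F$ be the solution of $D_\pm u=F$, $u(0)=0$, and put $K=D_+^{-1}D_-^{-1}$. Then $D_\pm K=D_\mp^{-1}$.

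**Lemma 3.** *For fixed $j$ and large $\lambda$,*
$$\|D_\pm^{-1}F\|_j^\infty\le\|F\|_j,\qquad \|D_\pm^{-1}F\|_{j+1}\le(1+o(1))\|F\|_j .$$

*Proof.* Let $u=D_\pm^{-1}F$, so that $D_\pm Z_Iu=Z_IF\mp[Z_I,X]u$. The flow of $X$ preserves $\overline\Omega$ and acts on $C^\alpha$ with norm at most $e^{C|t|}$. With (5), this gives
$$\partial_tU\ll\langle F\rangle+\mathsf C(1+\rho\partial)U,\qquad U=\langle u\rangle .$$
The $k$-th coefficient on the right involves only coefficients of $U$ of index at most $k$. So the inequality also holds when $U$ is a polynomial truncation of $\langle u\rangle$, which we now assume.

At $\rho=\rho(t)$, Leibniz' rule and $\sqrt\lambda\rho(t)\to0$ give
$$\Theta^j\big(\mathsf C(1+\rho\partial)U\big)\le C_j(1+\rho\partial)\Theta^jU\le o(1)\,\Theta^{j+1}U .$$
By the choice of $\rho(t)$ and of the weight,
$$\frac d{dt}\Big(e^{\sqrt\lambda(T-t)/2}\Theta^jU\Big)\le e^{\sqrt\lambda(T-t)/2}\Big(\Theta^j\langle F\rangle-(1-o(1))\Theta^{j+1}U\Big).$$
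Integrate, and remove the truncation by monotone convergence. ∎

**Proposition 4.** *For large $\lambda$, the operator $1-\mathcal AK$ is invertible on $\mathcal Y_0$, and its inverse is bounded uniformly in $\lambda$.*

*Proof.* By Lemma 2(i), $\mathcal A$ and $[X,\mathcal A]$ are uniformly bounded from $\mathcal Y_{j+2}$ to $\mathcal Y_j$. So $\mathcal AK$ is uniformly bounded on $\mathcal Y_0$. It suffices to show $\|(\mathcal AK)^k\|\le\frac12$ for the integer $k$ of Lemma 2(ii).

The coefficient of $\partial^j$ in $\Theta^{2k}$ is $4^{-k}\binom{2k}j\lambda^{k-j}$. It is at least $1/(2k+1)$ for $j=k$, and tends to infinity for $j<k$. Hence $\|\mathcal A^kw\|_0\le(\frac14+o(1))\|w\|_{2k}$. By Lemma 3, $\|\mathcal A^kK^k\|\le\frac14+o(1)$.

In $(\mathcal AK)^k$, move all factors $D_\pm^{-1}$ to the right using
$$D_\pm^{-1}\mathcal A=\mathcal AD_\pm^{-1}\mp D_\pm^{-1}[X,\mathcal A]D_\pm^{-1}.$$
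Each of the finitely many error terms has $k$ factors $\mathcal A$ or $[X,\mathcal A]$, and $2k+1$ factors $D_\pm^{-1}$. Reading from the right, the latter are always at least twice as numerous as the former. So each error term is uniformly bounded from $\mathcal Y_0$ to $\mathcal Y_1$. Its norm on $\mathcal Y_0$ is therefore $O(\lambda^{-1/2})$. ∎

## 4. The nonlinear terms

Write $z^\pm=D_\pm\eta$, and let $S_\eta(y,z)=\det''(\nabla\eta)[\nabla y,\nabla z]$, a symmetric bilinear form. Differentiating Piola's identity $\det'(\nabla\eta)[\nabla y]=\operatorname{div}((\operatorname{cof}\nabla\eta)^Ty)$ with respect to $\eta$ gives
$$S_\eta(y,z)=\operatorname{div}\Sigma_\eta(y,z),\qquad \Sigma_\eta(y,z)=\big(\operatorname{cof}'(\nabla\eta)[\nabla z]\big)^Ty .$$
Since $\operatorname{div}B_0=0$, we have $D_\pm\det\nabla\eta=(\det\nabla\eta)\operatorname{div}_\eta z^\pm$. Also $[D_\pm,\nabla_\eta]=-(\nabla_\eta z^\pm)^T\nabla_\eta$. Consequently
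$$\Box\det\nabla\eta=\operatorname{div}\big((\operatorname{cof}\nabla\eta)^T\Box\eta\big)+S_\eta(z^+,z^-). \tag{8}$$

For any $\eta$ with $\nabla\eta$ near the identity, put $E_\eta=(\det\nabla\eta)(\nabla\eta)^{-1}(\nabla\eta)^{-T}$ and define
$$G[\eta]=-\nabla_\eta q,\qquad \operatorname{div}(E_\eta\nabla q)=S_\eta(z^+,z^-),\qquad q|_\Gamma=0 .$$
By (8), for divergence-free initial velocity, (2) is equivalent to $\Box\eta=G[\eta]$ with the same initial conditions.

The pressure equation can be written
$$\nabla q=\mathcal P\big((1-E_\eta)\nabla q+\Sigma_\eta(z^+,z^-)\big).$$
By Lemma 1, it is solved by a Neumann series when $\rho$ and $\langle\nabla\eta-1\rangle_\rho$ are small. Thus $\nabla q$ and $G$ are holomorphic functions of $(\nabla\eta,z^\pm,\nabla z^\pm)$ in the complexified norm $\langle\cdot\rangle_\rho$.

Given $M$, choose a polynomial $\bar\eta=x+tv_0+\sum_{j=2}^{M+1}t^j\eta_j$ such that
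$$e:=\Box\bar\eta-G[\bar\eta]=O(t^M). \tag{9}$$
The $\eta_j$ are determined recursively, because the coefficient of $t^j$ in $X^2\bar\eta+G[\bar\eta]$ involves only coefficients of $\bar\eta$ up to order $j+1$. For smooth data, (9) holds in every $C^k$. For analytic data, the holomorphy just noted shows that the $\eta_j$ are analytic and that (9) holds in $\langle\cdot\rangle_\rho$ for small fixed $\rho$.

Define $R(w)=G[\bar\eta+w]-G[\bar\eta]-\mathcal Aw$ and $\zeta=(\zeta^+,\zeta^-)=(D_+w,D_-w)$.

**Lemma 5.** *Let $(\|\cdot\|,\|\cdot\|_*)$ be either the pair $(L^2,L^\infty)$ or, for analytic data and small $\rho$, the pair $(\langle\cdot\rangle_\rho,\langle\cdot\rangle_\rho)$. If $t$ and $\|\nabla w\|_*$ are small, then $\|R(w)\|\le C\mathcal R$ uniformly in $\rho$, where*
$$\mathcal R=(t+\|\nabla w\|_*)\|\nabla w\|+\|w\|+(1+\|\nabla\zeta\|_*)\|\zeta\| .$$

*Proof.* In both cases $\|\cdot\|_*$ is an algebra norm, $\|fg\|\le\|f\|_*\|g\|$, and $\mathcal P$ and $\nabla\Delta^{-1}$ are bounded in $\|\cdot\|$. Let $\eta=\bar\eta+w$, and mark quantities belonging to $\bar\eta$ with a bar. By the symmetry of $S_\eta$, the difference $\pi=q-\bar q$ solves $\operatorname{div}(E_\eta\nabla\pi)=\operatorname{div}(F_1+F_2)$, where
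$$F_1=-(E_\eta-E_{\bar\eta})\nabla\bar q+(\Sigma_\eta-\Sigma_{\bar\eta})(\bar z^+,\bar z^-),\qquad F_2=\Sigma_\eta(\zeta^+,\bar z^-)+\Sigma_\eta(\zeta^-,\bar z^++\zeta^+).$$
We have $\|F_2\|\le C\mathcal R$, and hence $\|\nabla\pi\|\le C(\|\nabla w\|+\mathcal R)$.

Let $F_0$ be the part of $F_1$ linear in $\nabla w$, with coefficients frozen at $t=0$. Then $\|F_1-F_0\|\le C\mathcal R$. Since $\|\nabla\eta-1\|_*\le C(t+\|\nabla w\|_*)$, we obtain $\nabla\pi=\mathcal PF_0+O(\mathcal R)$ and
$$G[\eta]-G[\bar\eta]=(\nabla w)^T\nabla p_0-\mathcal PF_0+O(\mathcal R).$$
Finally,
$$\operatorname{div}F_0=\operatorname{div}\big((\nabla w+\nabla w^T-\operatorname{div}w)\nabla p_0\big)+{\det}'''(1)[\nabla w,\nabla\bar z^+(0),\nabla\bar z^-(0)].$$
The two terms containing $\nabla\operatorname{div}w$ cancel. So $\operatorname{div}F_0=\Delta(\nabla p_0\cdot w)+Lw$, with $L$ of first order. Therefore
$$(\nabla w)^T\nabla p_0-\mathcal PF_0=\mathcal Aw-(\nabla^2p_0)w-\nabla\Delta^{-1}Lw=\mathcal Aw+O(\|w\|).\qquad∎$$

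## 5. Wave packets

Choose a unit vector $\xi_0$ orthogonal to $n_0$ and to $B_0(x_0)$, and put $\theta=n_0+i\xi_0$. Choose a real analytic function $\psi$ with $\psi(x_0)=0$ and $\nabla\psi(x_0)=\xi_0$, and a width $\ell$, as follows.

**Case I: $d\ge3$ or $B_0\equiv0$.** Take $\ell=\lambda^{-\beta}$ and require
$$|X\psi|+|X^2\psi|\le C\big(|r|+|x-x_0|^{1/\beta}\big).$$
If $B_0$ vanishes on $\Gamma$ near $x_0$, this is automatic. Otherwise $B_0(x_0)\ne0$, and the flow-box theorem gives a local solution of $X\psi=0$ with the prescribed value and gradient at $x_0$. Take a global analytic function with the same Taylor expansion to sufficiently high order.

**Case II: $d=2$ and $B_0\not\equiv0$.** Here $B_0(x_0)=0$. Take $\ell=\lambda^{-1/2-\beta}$ and any $\psi$.

Let $Q$ be analytic and comparable to $|x-x_0|^2$ on $\overline\Omega$. Define
$$\Psi=\lambda(r+i\psi)-\ell^{-2}Q,\qquad W=-i\lambda^{-1}\big(n_0\,\partial_{\xi_0}-\xi_0\,\partial_{n_0}\big)e^\Psi .$$
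Then $\operatorname{div}W=0$ exactly.

Put $h=1+\lambda|r|+|x-x_0|/\ell$. Write $g=\mathcal O(\lambda^\gamma)$ if $|g(z)|\le\lambda^{\gamma+o(1)}h(x)^C$ for $x\in\overline\Omega$. For smooth data we require this for $z=x$. For analytic data we require it for all complex $z$ with $|z-x|\le\lambda^{-1}\log^2\lambda$. A fixed smooth, respectively analytic, function bounded on $\overline\Omega$ by $C(|r|+|x-x_0|^\mu)$ is $\mathcal O(\lambda^{-1}+\ell^\mu)$.

Since $\ell+(\lambda\ell)^{-1}\le2\lambda^{-\beta}$, we have $\nabla\Psi=\lambda\theta+\mathcal O(\lambda^{1-\beta})$. All derivatives of $\Psi$ are $\mathcal O(\lambda^{1+2\beta})$. Moreover,
$$X^j\Psi=\mathcal O(\lambda^{1/2-\beta}),\qquad j=1,2 .$$
In Case I this follows from $X^jr=O(|r|)$, the choice of $\psi$, and $\ell^{-2}=\lambda^{2\beta}$. In Case II it follows from $X^j(r+i\psi)=O(|x-x_0|)$ and $X^jQ=O(|x-x_0|^2)$.

Using also $\nabla p_0(x_0)\cdot\theta=1$, we obtain for every multi-index $\gamma$
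$$\begin{gathered}
\partial_x^\gamma W=\lambda^{|\gamma|}\big(\theta^\gamma\theta+\mathcal O(\lambda^{-\beta})\big)e^\Psi,\qquad XW=\mathcal O(\lambda^{1/2})e^\Psi,\\
X^2W=\mathcal O(\lambda^{1-\beta})e^\Psi,\qquad \nabla(\nabla p_0\cdot W)-\lambda W=\mathcal O(\lambda^{1-\beta})e^\Psi .
\end{gathered}\tag{10}$$
Since $\mathcal PW=0$,
$$\mathcal AW-\lambda W=(1-\mathcal P)\big(\nabla(\nabla p_0\cdot W)-\lambda W\big). \tag{11}$$

**Lemma 6.** *If the datum and $g$ are analytic and $g=\mathcal O(1)$, then for fixed $j$ and $0\le t\le T$,*
$$\big((1+\lambda^{-1}\partial)^j\langle ge^\Psi\rangle\big)(\rho(t))\le\lambda^{\beta/5+o(1)}e^{\sqrt\lambda(T-t)/2}.$$

*Proof.* The pointwise seminorm $|u|_{\rho,x}=\sum_k\frac{\rho^k}{k!}\sup_{|I|=k}|Z_Iu(x)|$ is submultiplicative. Let $\rho=O(\lambda^{-1}\log\lambda)$. By (4), $|g|_{\rho,x}\le\lambda^{o(1)}h(x)^C$.

Since $m(x_0)<1+\delta$ and $\epsilon_0\le1$, every letter satisfies
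$$|Z\Psi(x)|\le(1+\delta)\lambda+C\lambda^{1-\beta}|x-x_0|/\ell .$$
By (4), words of length at least two contribute $O(\rho^2\lambda^{1+2\beta})=o(1)$ to $|\Psi|_{\rho,x}$. Now use
$$|e^\Psi|_{\rho,x}\le|e^{\Psi(x)}|\exp|\Psi-\Psi(x)|_{\rho,x},\qquad |e^\Psi|=e^{-\lambda|r|-Q/\ell^2}.$$
This gives $|ge^\Psi|_{\rho,x}\le\lambda^{o(1)}e^{(1+\delta)\lambda\rho}$, uniformly in $x$.

Let $P$ be the series defined like $\langle ge^\Psi\rangle$, with $L^\infty$ in place of $C^\alpha$. Bounding each coefficient by the last estimate at radius $(1+\delta)\rho$ and summing, we get $P(\rho)\le\lambda^{o(1)}e^{(1+3\delta)\lambda\rho}$. Interpolation between $C^0$ and $C^1$ gives
$$\langle ge^\Psi\rangle\ll C\lambda^\alpha(1+\lambda^{-1}\partial)P .$$
Also $\lambda^{-j}P^{(j)}(\rho)\le j!\,P(\rho+\lambda^{-1})$. The lemma follows because $\lambda\rho(t)=1+\sqrt\lambda(T-t)/2$ and $\alpha+\frac32\delta\kappa\le\beta/5$. ∎

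## 6. Proof of Theorem A

### 6.1. Construction of the solution

Assume first that the datum is analytic and $x_0$ is strictly unstable. Take $M=\kappa+3$ in (9), so that $\sqrt\lambda\|e\|_0\le\lambda^{-1}$ for large $\lambda$. Define
$$w_{\rm ap}=\lambda^{-1-\beta-\kappa}\sinh(\sqrt\lambda t)\operatorname{Re}W,\qquad e_{\rm ap}=(\Box-\mathcal A)w_{\rm ap},$$
and the norm
$$\mathcal N(w)=\sqrt\lambda\Big(\|w\|_1^\infty+\|w\|_2+\sum_\pm\big(\|D_\pm w\|_0^\infty+\|D_\pm w\|_1\big)\Big).$$
We have $\lambda^{-\kappa}\cosh(\sqrt\lambda t)\le e^{-\sqrt\lambda(T-t)}$. So (10), (11) and Lemma 6 give, for large $\lambda$,
$$\mathcal N(w_{\rm ap})\le\lambda^{-3\beta/4},\qquad \sqrt\lambda\|e_{\rm ap}\|_0\le\lambda^{-7\beta/4}. \tag{12}$$
Lemma 3 gives $\mathcal N(KF)\le C\sqrt\lambda\|F\|_0$.

By the definition of $\Theta$, each of
$$\|\nabla w\|_0^\infty,\quad \sqrt\lambda\|\zeta\|_0^\infty,\quad \sqrt\lambda\|\nabla w\|_0,\quad \lambda^{3/2}\|w\|_0,\quad \lambda\|\zeta\|_0,\quad \|\nabla\zeta\|_0$$
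is at most $C\mathcal N(w)$. The time weight is at least $1$. Hence, when $\mathcal N(w)$ is small, Lemma 5 yields
$$\sqrt\lambda\|R(w)\|_0\le C\big(T+\mathcal N(w)\big)\mathcal N(w). \tag{13}$$

We seek $\eta=\bar\eta+w_{\rm ap}+KF$. The equation $\Box\eta=G[\eta]$ becomes
$$F=\Phi(F):=(1-\mathcal AK)^{-1}\big(R(w_{\rm ap}+KF)-e-e_{\rm ap}\big).$$
Let $\mathcal B=\{F:\sqrt\lambda\|F\|_0\le\lambda^{-5\beta/4}\}$, a ball in the complex space $\mathcal Y_0$. Proposition 4, (12) and (13) show that
$$\sqrt\lambda\|\Phi(F)\|_0\le C\lambda^{-3\beta/2}\qquad\text{on }3\mathcal B .$$
The map $\Phi$ is holomorphic along complex lines, by Section 4 and Fubini's theorem. By Cauchy's inequality, its Lipschitz constant on $\mathcal B$ is $O(\lambda^{-\beta/4})$. So $\Phi$ has a fixed point in $\mathcal B$. It is real, since iteration from $0$ preserves real functions.

As $F\in L^1_tC^k$ for all $k$, the equation shows that $\eta$ is smooth on $[0,T]\times\overline\Omega$. Also $\|\eta-x\|_{C^1}=o(1)$, so $\eta(t)$ is an embedding. Its initial velocity is
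$$v_0+\lambda^{-1/2-\beta-\kappa}\operatorname{Re}W .$$
This field is divergence-free and, by (10), tends to $v_0$ in $C^\kappa$. Thus $\eta$ solves (2) and defines a smooth solution of (1).

### 6.2. Lower bounds

Since $\mathcal N(KF)=o(\lambda^{-\beta})$, at time $T$ we have, uniformly on $\overline\Omega$,
$$\begin{aligned}
\partial_t\eta&=\partial_t\bar\eta+\tfrac12\lambda^{-1/2-\beta}\big(\operatorname{Re}(\theta e^\Psi)+o(1)\big),\\
\nabla\eta&=1+\tfrac12\lambda^{-\beta}\big(\operatorname{Re}(\theta\otimes\theta\,e^\Psi)+o(1)\big).
\end{aligned}\tag{14}$$
The field $\partial_t\bar\eta$ is Lipschitz uniformly in $\lambda$.

Choose $x_1\in\Gamma$ with $x_1=x_0+\frac\pi{2\lambda}\xi_0+O(\lambda^{-2})$. Then $e^{\Psi(x_0)}=1$ and $e^{\Psi(x_1)}=i+o(1)$. By (14), the velocities at these two labels differ by at least $c\lambda^{-1/2-\beta}$. The normal at $\eta(T,x)$ is proportional to $(\nabla\eta)^{-T}n(x)$. At both labels its $\xi_0$-component is therefore $\frac12\lambda^{-\beta}(\operatorname{Im}e^\Psi+o(1))$. Hence
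$$\|v(T)\|_{C^{1/2+2\beta}}\ge c\lambda^\beta,\qquad \|n(T)\|_{C^{2\beta}}\ge c\lambda^\beta. \tag{15}$$

For the Sobolev norm, choose at least $c(\lambda\ell)^{d-1}$ points $y_i\in\Omega$ that lie within distance $\ell$ of $x_0$, at distance $2/\lambda$ from $\Gamma$, and at least $3/\lambda$ apart. The balls $O_i$ with centre $\eta(T,y_i)$ and radius $1/\lambda$ are disjoint and lie in $\Omega_T$. By (14), uniformly for $|y|<1$,
$$v\big(T,\eta(T,y_i)+y/\lambda\big)=\text{const}+\tfrac12\lambda^{-1/2-\beta}\big(\operatorname{Re}(e^{\Psi(y_i)}\theta e^{\theta\cdot y})+o(1)\big).$$
Since $|e^{\Psi(y_i)}|\ge c$, the profile in parentheses has $L^2$ distance at least $c$ from the affine functions of $y$.

For $1<s<2$, apply the fractional Poincaré inequality to $\nabla v$ on each ball, followed by the ordinary one. This gives
$$\|v(T)\|_{H^s}^2\ge c\lambda^{2s}\sum_i\inf_{P\text{ affine}}\|v(T)-P\|_{L^2(O_i)}^2\ge c\,\ell^{d-1}\lambda^{2s-2-2\beta}. \tag{16}$$
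In both Cases I and II, the right side tends to infinity for $s=s_*+d\beta$. The same arguments apply to $\partial_t\eta(T)$ on $\Omega$.

### 6.3. General data

Every datum with an unstable point $x_0$ is a $C^\infty$ limit of analytic data with a strictly unstable point. We show this in two steps.

First let $u$ be the rigid rotation field in the first two coordinates, so that $\operatorname{tr}(\nabla u)^2=-2$. The Taylor coefficients for the velocities $v_0\pm\epsilon u$ have sum $2a-4\epsilon^2\partial_n\Delta^{-1}1$. This is negative at $x_0$, so one of the two signs makes $x_0$ strictly unstable.

Next extend $v_0$, $B_0$ and a defining function of $\Omega$ smoothly to the whole space, constant near infinity, and apply the heat semigroup. This gives analytic domains $\{r_\epsilon<0\}$ and analytic fields, converging in $C^\infty$. Restore the constraints by subtracting gradients, using a Dirichlet problem for $v$ and a Neumann problem for $B$. The corrections are analytic and tend to $0$ in $C^\infty$. If $d=2$, also subtract $c_\epsilon\nabla^\perp r_\epsilon$ from $B$, with $c_\epsilon\to0$, so that $B$ vanishes at a boundary point tending to $x_0$. The Taylor coefficients converge, so strict instability persists. A zero magnetic field remains zero.

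For each large $j$, choose such an analytic datum within $1/j$ of the given one in $C^j$. If the given datum is already analytic and strictly unstable, keep it. Apply Sections 6.1 and 6.2 with $\kappa=j$ and $\beta=1/j$. Choose $\lambda$ so large that, in the original time scale, $T<1/j$, the velocity perturbation is smaller than $1/j$ in $C^j$, and the norms in (15) and (16) exceed $j$. For each fixed $\varepsilon$, the norms in Theorem A dominate these up to an absolute constant once $j$ is large. ∎

## 7. Proof of Theorem B

Here $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\Omega)$. For $\Lambda\in\mathbb N$, let $\mathcal F_\Lambda\subset\mathcal U$ consist of the velocities that have an $H^s$ solution on $[0,1/\Lambda]$ with $\|D_\pm\eta\|_{L^\infty H^s}\le\Lambda$. It suffices to show that $\mathcal F_\Lambda$ is nowhere dense.

Smooth fields are dense in $\mathcal U$: approximate and apply $1-\mathcal P$. Fix a smooth $v_0\in\mathcal U$ and make the normalizations of Section 1. The rescaling of time only changes the constants. With $W$ from Section 5, put $V=\operatorname{Re}W/\|\operatorname{Re}W\|$.

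We have $\|h^Ce^\Psi\|\le C'\|e^\Psi\|$ and $|\operatorname{Re}(\theta e^\Psi)|=|e^\Psi|$. So (10) gives
$$\|V\|_{H^s}\le C\lambda^s,\qquad \|X^2V\|+\|\nabla(\nabla p_0\cdot V)-\lambda V\|=o(\lambda). \tag{17}$$
We also claim
$$|(u,V)|\le C\lambda^{-s}\|u\|_{H^s}. \tag{18}$$
Outside any fixed neighbourhood of $x_0$, $V$ is $O(\lambda^{-\infty})$. Near $x_0$, use coordinates that include $\psi$ and $r$. There $V=\operatorname{Re}(e^{i\lambda\psi}g)$, with $\|\partial_\psi^jg\|\le C_j\ell^{-j}$ for all $j$, and $\ell^{-1}\le\lambda^{3/5}$. After a cutoff, the Fourier transform of $V$ in $\psi$ is therefore $O(\lambda^{-\infty})$ in $L^2$ at frequencies below $\lambda/2$. The same holds after multiplication by the Jacobian, and (18) follows.

Fix $\epsilon>0$. We show that, for large $\lambda$, the $H^s$ ball of radius $\lambda^{-s-1}$ about $v_0+\epsilon\lambda^{-s}V$ misses $\mathcal F_\Lambda$. By (17) its centre is within $C\epsilon$ of $v_0$, so this proves the theorem.

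Suppose otherwise along a sequence $\lambda\to\infty$, and let $\eta$ be the corresponding solutions. Since $s>2$, identity (8) holds for them by approximation, so $\Box\eta=G[\eta]$ for small times. Take $M\ge2s$ in (9) and put $w=\eta-\bar\eta$. Then
$$\Box w=\mathcal Aw+R(w)-e,\qquad \|\zeta\|_{H^s}\le C,\qquad \|w\|_{H^s}\le Ct .$$
Sobolev embedding, Lemma 5 and interpolation give
$$\|R(w)\|\le C(t\|\nabla w\|+\|w\|+\|\zeta\|),\qquad \|\mathcal Aw\|+\|\nabla w\|\le C(\lambda\|w\|+\lambda^{1-s}t).$$
As $X$ is skew-symmetric, $\mathcal E=\sqrt\lambda\|w\|+\|\zeta\|$ satisfies
$$\mathcal E'\le C\big(\sqrt\lambda\,\mathcal E+\lambda^{1-s}t+t^M\big),\qquad \mathcal E(0)\le C\lambda^{-s}.$$
Fix $\tau>0$. For $t\le\tau/\sqrt\lambda$, Grönwall's inequality gives $\mathcal E\le C_\tau\lambda^{-s}$. Hence $\|\nabla w\|\le C_\tau\lambda^{1/2-s}$ and $\|R(w)\|\le C_\tau\lambda^{-s}$.

By (8) and (9), $\det\nabla\bar\eta=1+O(t^M)$. Comparing with $\det\nabla\eta=1$ gives
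$$\|\operatorname{div}w\|\le C(t\|\nabla w\|+t^M)\le C_\tau\lambda^{-s}.$$
Since $\operatorname{div}V=0$ and $\nabla p_0$ is normal on $\Gamma$,
$$(\mathcal Aw,V)=\int_\Gamma(w\cdot n)(\nabla p_0\cdot V)=\big(w,\nabla(\nabla p_0\cdot V)\big)+(\operatorname{div}w,\nabla p_0\cdot V).$$
By (17), the function $y=(w,V)$ therefore satisfies
$$y''=\lambda y+o(\lambda^{1/2-s}),\qquad y(0)=0,\qquad y'(0)=(\epsilon+o(1))\lambda^{-s}.$$
It follows that $\lambda^sy'(\tau/\sqrt\lambda)\to\epsilon\cosh\tau$. But (18) bounds $\lambda^s|y'|$ by a constant independent of $\tau$. For large $\tau$ this is a contradiction. ∎

## 8. Proof of Theorem C

We use Alinhac's good unknown [1], as in [5]. The additional ingredient is Step 4.

The absence of unstable points and compactness give $c_1>0$ and $C_1\ge0$ with
$$a+C_1|B_0|^2\ge c_1\quad\text{on }\Gamma, \tag{19}$$
where $C_1=0$ if $d\ge3$. After decreasing $c_1$, this holds for all nearby data. All constants below are uniform along the sequence, so we drop its index.

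In this section $Z_i=\partial_i-N_iN\cdot\nabla$, and $Z_I$ ranges over products of $k$ of these fields. Let $n(t)$, $a(t)=-n(t)\cdot\nabla_\eta q$ and $dS_t$ be the normal, Taylor coefficient and surface measure of $\Gamma_t$, pulled back to $\Gamma$. Put $h_I=n(t)\cdot Z_I\eta$ and
$$\mathcal E(t)=1+\sup_{[0,t]}\Big(\sum_\pm\|z^\pm\|_{H^k}^2+\sum_I\|h_I\|_{L^2(\Gamma)}^2\Big).$$
We work while $t\sqrt{\mathcal E}$, and hence $\|\eta-x\|_{H^k}$, is small. The letter $P$ denotes increasing functions of $\mathcal E(t)$.

**Step 1: pressure and vorticity.** The pressure equation gives $\|q\|_{H^k}\le P$. From $D_\mp z^\pm=-\nabla_\eta q$ we get $\|\partial_tz^\pm\|_{H^{k-1}}\le P$. Differentiating the pressure equation then gives $\|\partial_tq\|_{H^k}\le P$. Thus $a(t)$, the density of $dS_t$, and their $D_\pm$ derivatives are bounded by $P$.

The quantity $D_\mp\operatorname{curl}_\eta z^\pm$ is bilinear in $\nabla_\eta z^+$ and $\nabla_\eta z^-$, and $\operatorname{div}_\eta z^\pm=0$. Transport estimates, and the replacement of $\nabla_\eta$ by $\nabla$ at cost $tP$, give
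$$\|z^\pm\|_{H^{k-1}}+\|\operatorname{curl}z^\pm\|_{H^{k-1}}+\|\operatorname{div}z^\pm\|_{H^{k-1}}\le C+tP. \tag{20}$$
At every point of $\overline\Omega$, the matrix $\nabla z$ is a linear function, with smooth coefficients, of the $Z_iz$, $\operatorname{curl}z$ and $\operatorname{div}z$. Iterating this and using (20),
$$\|z^\pm\|_{H^k}\le C\sum_I\|Z_Iz^\pm\|_{L^2}+C+tP. \tag{21}$$

**Step 2: good unknowns.** Set $f^\sharp=Z_If-Z_I\eta\cdot\nabla_\eta f$. Apply $Z_I$ to the identity $\partial_jf=\partial_j\eta\cdot\nabla_\eta f$. The commutators and the intermediate Leibniz terms are $O(\|f\|_{H^k})$ in $L^2$, since $k-2>d/2$. Hence
$$\|Z_I\nabla_\eta f-\nabla_\eta f^\sharp\|_{L^2}\le C\|f\|_{H^k}.$$
It follows that
$$D_\mp(z^\pm)^\sharp+\nabla_\eta q^\sharp,\qquad \operatorname{div}_\eta(z^\pm)^\sharp,\qquad q^\sharp$$
are all bounded by $P$ in $L^2(\Omega)$.

**Step 3: the energy.** On $\Gamma$ we have $q^\sharp=a(t)h_I$. The vector $D_\pm n(t)+(\nabla_\eta z^\pm)^Tn(t)$ is parallel to $n(t)$. Also, on $\Gamma$ the commutator $[X,Z_I]$ is a combination of products of at most $k$ of the $Z_i$. Therefore
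$$\|n(t)\cdot(z^\pm)^\sharp-D_\pm h_I\|_{L^2(\Gamma)}\le P .$$
Pair the first expression in Step 2 with $(z^\pm)^\sharp$ and integrate by parts. This gives
$$\frac d{dt}\Big(\|(z^\pm)^\sharp\|_{L^2}^2+\int_\Gamma a(t)h_I^2\,dS_t\Big)\le P .$$
Integrate in time, and replace $a(t)\,dS_t$ by its initial value at cost $tP$. By (20), $\|Z_Iz^\pm-(z^\pm)^\sharp\|_{L^2}\le C+tP$. With (19) we obtain
$$\|Z_Iz^\pm\|_{L^2}^2+\|h_I\|_{L^2(\Gamma)}^2\le C+tP+CC_1\int_\Gamma|B_0|^2h_I^2\,dS. \tag{22}$$

**Step 4: the last term is of lower order.** This term is present only if $d=2$. Let $\sigma$ be arclength on $\Gamma$. There each $Z_i$ is a smooth multiple of $\partial_\sigma$, and $X=g\,\partial_\sigma$ with $g$ smooth and $|g|=|B_0|$. So $g\,\partial_\sigma^k\eta$ equals $\partial_\sigma^{k-1}X\eta$ up to derivatives of $\eta$ of order at most $k-1$. The trace inequality and (20) give
$$\int_\Gamma|B_0|^2h_I^2\,dS\le C+C\|X\eta\|_{H^{k-1}}\|X\eta\|_{H^k}\le C\sqrt{\mathcal E}+tP .$$

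Combining this with (21) and (22) gives $\mathcal E\le C\sqrt{\mathcal E}+tP(\mathcal E)$. A continuity argument bounds $\mathcal E$ on a uniform time interval. ∎
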